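# Polynomial χ-bounds for forests of double stars, and almost polynomial bounds for all paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scott, Seymour and Spirkl proved that graphs excluding a fixed induced double star have chromatic number at most polynomial in the clique number ω. We extend this to every forest whose components are double stars or are obtained from $P_5$ by multiplying a leaf. This settles the polynomial Gyárfás–Sumner conjecture for all $P_5$-free forests, and for an infinite family of trees containing $P_5$. If paths and brooms of any length are also allowed as components, we obtain $\chi\le\omega^{(\log\omega)^{o(1)}}$. For $P_t$-free graphs with $t\ge7$, the previous bounds were exponential.

## 1. Introduction

Graphs are finite and simple, copies are induced, and logarithms have base 2. Let $f_H(w)$ be the supremum of $\chi(G)$ over all $H$-free graphs $G$ with $\omega(G)\le w$. A forest $H$ is *good* if $f_H$ is bounded by a polynomial. The polynomial Gyárfás–Sumner conjecture asserts that every forest is good.

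A *double star* is a tree with at most two vertices of degree more than one. For $k\ge0$ and $s\ge1$, the *broom* $\mathrm{Br}(k,s)$ consists of a path $p_0\cdots p_k$ and $s$ further vertices adjacent only to $p_k$. Thus $\mathrm{Br}(k,1)$ is the $(k+2)$-vertex path $P_{k+2}$. A *caterpillar* is a tree obtained from a path by attaching leaves. Double stars and brooms are caterpillars.

### Previous results

To my knowledge, the best previous results are the following.

* Double stars are good (Scott, Seymour and Spirkl [9]), and $P_5$ is good (Nguyen [5]). No other tree was known to be good.
* A good forest stays good after adding, as a new component, a star [8], a good path [1], or more generally a good broom [4]. The case of disjoint unions of double stars, that is, of general $P_5$-free forests, is recorded as open in [4].
* Huang, Zhou and Zhou [3] proved $f_{P_6}(w)\le w^{O(\log w)}$.
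* For $t\ge7$, the known bounds on $f_{P_t}$ were exponential. Gyárfás [2] proved $(t-1)^{w-1}$, and Oum [7] recently obtained $3(t-3)^{w+4}$.

### New results

**Theorem 1.** *Let $H$ be a forest in which every component is a double star or a broom $\mathrm{Br}(3,s)$, for some $s\ge1$. Then $H$ is good. In particular, every $P_5$-free forest is good.*

**Theorem 2.** *Let $H$ be a forest in which every component is a double star or a broom; for instance, let $H$ be any path. There is $c=c(H)$ such that*
$$f_H(w)\le w^{\,2^{c\sqrt{\log\log w}}}\qquad\text{for all } w\ge4 .$$

The exponent in Theorem 2 grows more slowly than every positive power of $\log w$. The theorem therefore improves the known bound for every $P_t$ with $t\ge6$. It does not show that these paths are good; that question remains open.

Both theorems follow from two general results.

**Theorem 3.** *For every caterpillar $T$ there is $c$ such that, for every graph $H$ and every $w\ge2$, the disjoint union $T\sqcup H$ satisfies*
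$$f_{T\sqcup H}(w)\le w^c\max\{1,f_T(w),f_H(w)\}.$$

Let $J$ be a non-null graph. A graph $\Gamma$ is a *$(J,\ell)$-pattern* of $G$ if, for every $I\subseteq V(\Gamma)$ with $|I|\le\ell$, there are disjoint sets $X_i\subseteq V(G)$ $(i\in I)$ such that:

* each $X_i$ induces a copy of $J$; and
* for distinct $i,j\in I$, the set $X_i$ is complete to $X_j$ if $ij\in E(\Gamma)$, and anticomplete to $X_j$ otherwise.

**Theorem 4.** *For all $k\ge0$ and $s\ge1$ there is $c$ with the following property. Let $w,\ell\ge2$ and $m,F\ge1$ be integers, let $J$ be a non-null graph, and let $G$ be a $\mathrm{Br}(k,s)$-free graph with $\omega(G)\le w$. Suppose that*

* *every $J$-free induced subgraph of $G$ has chromatic number at most $m$; and*
* *every $(J,\ell)$-pattern of $G$ has chromatic number at most $F$.*

*Then $\chi(G)\le(w\ell|J|F)^c\,m$.*

The proofs of Theorems 3 and 4 use only Ramsey's theorem. To deduce Theorems 1 and 2 we use three results quoted above: double stars are good [9], $P_5$ is good [5], and $f_{P_t}(w)$ is finite [2]. The result of [5] is needed only for the components $\mathrm{Br}(3,s)$ in Theorem 1.

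### Notation

For $X\subseteq V(G)$, write $\chi(X)$ and $\omega(X)$ for $\chi(G[X])$ and $\omega(G[X])$. We call $X$ *connected* if it is nonempty and $G[X]$ is connected, and we identify components with their vertex sets.

Let $N(X)$ be the set of vertices outside $X$ with a neighbour in $X$, and put $N(v)=N(\{v\})$. Let $X\langle Z\rangle$ be the set of vertices of $X$ adjacent to every vertex of $Z$. Two sets *touch* if they intersect or there is an edge between them.

We use Ramsey's theorem in this standard form: if $w\ge2$, $\omega(X)\le w$ and $|X|\ge w^s$, then $X$ contains a stable set of size $s$.

## 2. Adding a caterpillar

In this section we prove Theorem 3. The argument combines a variant of the unsplittable sets of [1] with the use of a sequence of maximum cliques from [9, 5.4].

Let $h=|T|$ and $m=\max\{1,f_T(w),f_H(w)\}$; we may assume that $m$ is finite. Let $G$ be $(T\sqcup H)$-free with $\omega(G)\le w$. Then:

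> $(\dagger)$ Every set disjoint from and anticomplete to a copy of $T$ has chromatic number at most $m$.

For $z\ge m$ and $D\subseteq V(G)$, define
$$\mathrm{Sp}_z(D)=\{v\in V(G):\chi(D\cap N(v))\le z\}.$$

**Lemma 2.1.** *If $\chi(D)>3hz$, then $\chi(\mathrm{Sp}_z(D))\le m$.*

*Proof.* Otherwise $\mathrm{Sp}_z(D)$ contains a copy of $T$. Deleting this copy and its neighbours from $D$ leaves chromatic number more than $3hz-h(z+1)\ge m$, contrary to $(\dagger)$. ∎

Call $D$ *$z$-unsplittable* if there are no disjoint nonempty $A,B\subseteq D$ with
$$\omega(A)+\omega(B)\le\omega(D)\qquad\text{and}\qquad\chi(D\setminus(A\cup B))\le z .$$

**Lemma 2.2.** *Every $X\subseteq V(G)$ can be partitioned into at most $w$ parts that are $z$-unsplittable, and a remainder of chromatic number at most $wz$.*

*Proof.* We may assume $X\neq\emptyset$. Start with the single part $X$. While some part $D$ is not $z$-unsplittable, replace it by sets $A,B$ as above and move the rest of $D$ to the remainder. The sum of the clique numbers of the parts never increases. So there are always at most $w$ parts, and there are fewer than $w$ steps. ∎

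A *$z$-pair* is a pair $(v,D)$ such that $D$ is $z$-unsplittable and both $D\cap N(v)$ and $D\setminus N(v)$ have chromatic number more than $z$. We allow $v\in D$. Put
$$n=w^{h+2},\qquad \lambda=6hw(nw)^{h+1}.$$

**Lemma 2.3.** *Let $z\ge m$, and let $(v,D)$ be a $\lambda z$-pair. Then there are an $h$-element set $\sigma$ and a $z$-pair $(v',D')$ such that:*

* *$\sigma\cup\{v'\}$ is a stable subset of $D\cap N(v)$ of size $h+1$; and*
* *$D'\subseteq D$ is disjoint from and anticomplete to $\sigma\cup\{v\}$.*

*Proof.* Let $A=D\cap N(v)$ and $B=D\setminus A$. For each $h$-element set $\sigma\subseteq A$, let $B_\sigma=B\setminus N(\sigma)$. This set is disjoint from and anticomplete to $\sigma\cup\{v\}$.

Fix a partition of each $B_\sigma$ as in Lemma 2.2. Let $U_\sigma$ be the union of the sets $\mathrm{Sp}_z(D')$ over its parts $D'$ with $\chi(D')>3hz$. By Lemma 2.1, $\chi(U_\sigma)\le wz$.

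Suppose that $v'\in A\setminus(\sigma\cup U_\sigma)$, that $\sigma\cup\{v'\}$ is stable, and that $\chi(B_\sigma\setminus N(v'))>4hwz$. Then some part $D'$ of $B_\sigma$ has $\chi(D'\setminus N(v'))>3hz$. Since $v'\notin U_\sigma$, we also have $\chi(D'\cap N(v'))>z$, and the lemma holds. So we may assume that
$$\chi(B_\sigma\setminus N(v'))\le4hwz \tag{2.1}$$
whenever $v'\in A\setminus(\sigma\cup U_\sigma)$ and $\sigma\cup\{v'\}$ is stable.

Let $A_1=A$. For $i=1,\dots,n$, let $Q_i$ be a maximum clique of $G[A_i]$. Obtain $A_{i+1}$ from $A_i$ by deleting $Q_i$, and deleting $U_\sigma$ for every $h$-element set $\sigma\subseteq Q_1\cup\dots\cup Q_i$. Put $A'=A_{n+1}$. Then
$$\chi(A\setminus A')\le nw+(nw)^hwz\le 2w(nw)^{h+1}z .$$

Let $B'$ be the set of vertices of $B$ that have a neighbour in every stable set formed by $h+1$ vertices from distinct cliques $Q_i$. Inequality (2.1) applies to each such stable set, with $v'$ its vertex in the latest clique. Hence
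$$\chi(B\setminus B')\le4hw(nw)^{h+1}z .$$
Thus $\chi(D\setminus(A'\cup B'))\le\lambda z$. Since $\chi(A),\chi(B)>\lambda z$, both $A'$ and $B'$ are nonempty.

By Ramsey's theorem, each vertex of $B'$ has a non-neighbour in fewer than $w^{h+1}$ of the cliques $Q_i$. Since $n=w^{h+2}$, a maximum clique of $G[B']$ is complete to some $Q_i$. Therefore
$$\omega(D)\ge|Q_i|+\omega(B')\ge\omega(A')+\omega(B').$$
This contradicts that $D$ is $\lambda z$-unsplittable. ∎

**Proof of Theorem 3.** Put $z=\lambda^hm$. It suffices to show that $\chi(G)\le4hw^2z$. Suppose not.

By Lemma 2.2 there is a $z$-unsplittable set $D_1$ with $\chi(D_1)>3hwz$. By Lemma 2.1, the set $X=D_1\setminus\mathrm{Sp}_z(D_1)$ has $\chi(X)>wz$. As $v$ ranges over a maximum clique of $G[X]$, the sets $X\setminus N(v)$ cover $X$. So some $v_1\in X$ has $\chi(X\setminus N(v_1))>z$, and $(v_1,D_1)$ is a $z$-pair.

Apply Lemma 2.3 repeatedly. For $i=1,\dots,h$, it turns $(v_i,D_i)$ into a set $\sigma_i$ and a $\lambda^{h-i}m$-pair $(v_{i+1},D_{i+1})$. The vertices $v_1,\dots,v_h$ and the sets $\sigma_1,\dots,\sigma_h$ induce an $h$-vertex path with $h$ leaves attached at each vertex. This graph contains a copy of $T$. The set $D_{h+1}$ is disjoint from and anticomplete to it, and $\chi(D_{h+1})>m$. This contradicts $(\dagger)$. ∎

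## 3. Patterns in broom-free graphs

In this section we prove Theorem 4. Fix $k,s,w,\ell,m,F,J,G$ as in its statement, and put
$$m_0=mw^s,\qquad n=w^k,\qquad K=n+\ell|J| .$$

### 3.1 Tame vertices, modules and cores

Let $v\notin X$. A *broom of length $j$ from $v$ into $X$* is a copy of $\mathrm{Br}(j,s)$ with $p_0=v$ and all other vertices in $X$. We say that $v$ is *$q$-tame to $X$* if there is no such broom of length at least $q$.

Tameness passes to subsets of $X$, and a vertex with no neighbour in $X$ is $q$-tame to $X$. We repeatedly use the following extension step, familiar from the Gyárfás path argument [2].

> **(E)** Let $Q$ be an induced path from $v$ to $u$, disjoint from $X$, in which only $u$ has a neighbour in $X$. Then $Q$ together with a broom of length $j$ from $u$ into $X$ forms a broom from $v$ of length $j+|E(Q)|$.

A *$q$-module of $Y$* is a connected set $D\subseteq Y$ such that every vertex of $Y\setminus D$ is $q$-tame to $D$.

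A *$(q,\mu)$-core* is a connected set $P$ such that $\chi(P\langle Z\rangle)>\mu$ whenever $Z\subseteq N(P)$, $|Z|\le K$, and every vertex of $Z$ is $q$-tame to $P$. Taking $Z=\emptyset$ shows that $\chi(P)>\mu$.

For an integer $a\ge1$, let $\mathsf S(q,a)$ be the following statement.

> For every integer $\mu\ge m_0$, every $X\subseteq V(G)$ with $\chi(X)>a\mu$ contains a $(q,\mu)$-core.

We prove $\mathsf S(q,a_q)$, for suitable $a_q$, by induction on $q$. A set with no $(q+1,\mu)$-core has many $q$-modules. Lemma 3.2 uses these modules to colour the set: modules that touch without being nested give patterns, and nested modules are controlled by the next lemma.

**Lemma 3.1.** *Let $0\le q\le k$. There do not exist vertices $y_1,\dots,y_n$ and sets $D_1\supseteq\dots\supseteq D_n$ satisfying all of the following.*

*(a) For $1\le p\le n$, we have $y_p\in N(D_p)$, and $y_p$ is $q$-tame to $D_p$.*

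*(b) For $1\le p<n$, we have $y_{p+1}\in D_p$, and $y_{p+1}$ is complete to $\{y_1,\dots,y_p\}\cap N(D_p)$.*

*(c) $D_n$ contains a stable set $X$ of size $s$ that is complete to $\{y_1,\dots,y_n\}\cap N(D_n)$.*

*Proof.* Suppose they exist, and choose $y_{n+1}\in X$. For $i\le n$, the set $D_i$ contains $X$ and all $y_j$ with $j>i$, but not $y_i$. In particular, $y_1,\dots,y_{n+1}$ are distinct.

For $i\le p\le n$, the vertices $y_i$ and $y_{p+1}$ are adjacent exactly when $y_i\in N(D_p)$. The sets $D_p$ are nested. So if $i<j<l$ and $y_iy_l$ is an edge, then $y_iy_j$ is an edge. Hence each $y_l$ forms a clique with its earlier neighbours, and has at most $w-1$ of them.

Consecutive vertices of the sequence are adjacent, so for each $i\le n$ there is a path from $y_i$ to $y_{n+1}$ with increasing indices. A shortest such path is induced. Replacing its last vertex by $X$ gives a broom from $y_i$ into $D_i$, whose length is one less than the number of edges of the path. By (a), the path has at most $q\le k$ edges.

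Counting backwards from $y_{n+1}$ gives
$$n+1\le\sum_{j=0}^k(w-1)^j\le w^k=n,$$
a contradiction. ∎

### 3.2 The main lemma

**Lemma 3.2.** *Let $0\le q\le k$, and assume $\mathsf S(q,a)$. Let $M\ge\mu\ge m_0$ be integers and let $Y\subseteq V(G)$. Suppose that for every $R\subseteq Y$ with $\chi(R)>a\mu$, there is a $q$-module $D$ of $Y$ with*
$$a\mu<\chi(D\cap R)\le M .$$
*Then $\chi(Y)\le8a^2n^3FM$.*

*Proof.* In this proof, "tame" means $q$-tame, "module" means $q$-module of $Y$, and $\partial C=N(C)\cap Y$.

**Step 1: choosing modules and bags.** We construct modules $C_1,C_2,\dots$ in turn. Given $C_1,\dots,C_{j-1}$, let $R=Y\setminus(C_1\cup\dots\cup C_{j-1})$. If $\chi(R)\le a\mu$, stop. Otherwise take $D$ as in the hypothesis, and choose a $(q,\mu)$-core $P\subseteq D\cap R$.

Start with the set $P$. As long as some vertex of $Y$ outside the current set is not tame to it, add one such vertex. The set stays connected, and it stays inside $D$ because $D$ is a module. The final set $C_j$ is a module. Define the *bag* $B_j=C_j\cap R$. It contains $P$, so the construction terminates.

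We claim that every $v\in\partial C_j$ has a neighbour in $P$. If not, let $u$ be the first neighbour of $v$ that was added. There is a broom of length at least $q$ from $u$ into the set present just before $u$ was added. The vertex $v$ has no neighbour in that set. By (E), $v$ is not tame to $C_j$, a contradiction.

Thus every vertex of $\partial C_j$ lies in $N(P)$ and is tame to $P$. Since $P$ is a core,
$$\chi(B_j\langle Z\rangle)>\mu\qquad\text{for all }Z\subseteq\partial C_j\text{ with }|Z|\le K. \tag{3.1}$$

Also $\chi(B_j)\le M$, and $B_j\cap C_i=\emptyset$ for $i<j$. The bags are pairwise disjoint, and they cover $Y$ apart from a set of chromatic number at most $a\mu$.

Recall that $K\ge n$ and $\mu\ge w^s$. By (3.1) and Ramsey's theorem, condition (c) of Lemma 3.1 holds whenever $y_1,\dots,y_n\in Y$ and $D_n$ is one of the $C_j$.

**Step 2: dividing the indices into $n$ levels.** Let $A_0$ be the set of all indices $j$. Given $A_h$, define
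$$E_h(j)=B_j\cap\bigcup\{\partial C_i:\ i\in A_h,\ i<j,\ C_i\subseteq C_j\}.$$
Let $A_{h+1}$ be the set of $j\in A_h$ such that $E_h(j)\langle Z\rangle\ne\emptyset$ for every $Z\subseteq\partial C_j$ with $|Z|\le n$.

We claim that $A_n=\emptyset$. Suppose that $j_0\in A_n$. For $p=1,\dots,n$, given $j_{p-1}\in A_{n-p+1}$, choose $y_p\in E_{n-p}(j_{p-1})$ complete to $\{y_1,\dots,y_{p-1}\}\cap\partial C_{j_{p-1}}$. Then choose $j_p\in A_{n-p}$ with $y_p\in\partial C_{j_p}$ and $C_{j_p}\subseteq C_{j_{p-1}}$. With $D_p=C_{j_p}$, this contradicts Lemma 3.1.

So the *levels* $A_h\setminus A_{h+1}$, for $0\le h<n$, partition the indices. For $j\in A_h\setminus A_{h+1}$, choose $Z_j\subseteq\partial C_j$ with $|Z_j|\le n$ and $E_h(j)\langle Z_j\rangle=\emptyset$. Put $S_j=B_j\langle Z_j\rangle$. By (3.1),
$$\chi(S_j\langle Z\rangle)>\mu\qquad\text{for all }Z\subseteq\partial C_j\text{ with }|Z|\le\ell|J|. \tag{3.2}$$

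**Step 3: each level gives a pattern.** Let $\Gamma_h$ be the graph on $A_h\setminus A_{h+1}$ in which $i<j$ are adjacent when $C_i$ touches $C_j$ and $C_i\not\subseteq C_j$. Then
$$\text{if } i<j \text{ are nonadjacent in }\Gamma_h,\text{ then }S_j\text{ is anticomplete to }C_i. \tag{3.3}$$
This is clear if the two modules do not touch. If $C_i\subseteq C_j$, it follows from $S_j\cap E_h(j)=\emptyset$.

We show that $\Gamma_h$ is a $(J,\ell)$-pattern. If $i<j$ are adjacent, then since $C_i$ is connected, there is a vertex $z_{ij}\in C_i\cap\partial C_j$. Every neighbour of $z_{ij}$ in $B_j$ lies in $\partial C_i$.

Let $I\subseteq V(\Gamma_h)$ with $|I|\le\ell$. For $j\in I$ in decreasing order, choose $X_j\subseteq S_j$ inducing a copy of $J$ and complete to:

* $z_{ij}$, for every neighbour $i<j$ of $j$ in $I$; and
* $X_l$, for every neighbour $l>j$ of $j$ in $I$.

Each such $X_l\subseteq B_l$ is complete to $z_{jl}$, and hence lies in $\partial C_j$. So we require adjacency to at most $\ell|J|$ vertices, all in $\partial C_j$. The choice is possible by (3.2), as $\mu\ge m$. By (3.3), sets with nonadjacent indices are anticomplete.

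Thus $\Gamma_h$ is a $(J,\ell)$-pattern, and $\chi(\Gamma_h)\le F$.

**Step 4: colouring one class.** Let $I$ be a stable set of some $\Gamma_h$, and let $L=\bigcup_{j\in I}B_j$. We prove that
$$\chi(L)\le7a^2n^2M. \tag{3.4}$$
This suffices. At most $nF$ such sets $L$ cover all the bags, so (3.4) gives
$$\chi(Y)\le a\mu+7a^2n^3FM\le8a^2n^3FM .$$

From now on, all indices of bags and modules belong to $I$. Since $I$ is stable,
$$\text{if } i<j\text{ and }C_i\text{ touches }C_j,\text{ then }C_i\subseteq C_j. \tag{3.5}$$

The *top* of a nonempty set $W\subseteq L$ is the largest $j$ with $W\cap B_j\neq\emptyset$.

**Claim A.** *Let $W\subseteq L$ be connected, with top $j$. Then $W\subseteq C_j$. If $W'$ is a component of $W\setminus B_j$ with top $i$, then $W'\subseteq C_i\subseteq C_j$, and some $y\in W\cap\partial C_i$ has a neighbour in $W'$.*

If $W\not\subseteq C_j$, then some $x\in W\setminus C_j$ has a neighbour in $C_j$. The bag of $x$ has index less than $j$, contrary to (3.5). So $W\subseteq C_j$. Likewise $W'\subseteq C_i$, and then $C_i\subseteq C_j$ by (3.5). Finally, some $y\in W\cap B_j$ has a neighbour in $W'$, and $y\notin C_i$ since $i<j$. This proves Claim A.

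For $z\in L$, let
$$U(z)=\bigcup\{B_j:\ j\in I,\ z\in\partial C_j\}.$$

**Claim B.** *For every $z\in L$, we have $\chi(U(z)\setminus N(z))\le2aM$.*

Otherwise, by $\mathsf S(q,a)$, there is a $(q,2M)$-core $W\subseteq U(z)\setminus N(z)$. Let $j$ be its top. Since $\chi(W)>M$, the set $W\setminus B_j$ is nonempty; let $i$ be its top.

By Claim A, $W\cup C_i\subseteq C_j$, and there is $y\in W\cap\partial C_i$. Both $B_i$ and $B_j$ meet $U(z)$, so $z\in\partial C_i\cap\partial C_j$. By (3.2), some $u\in S_i$ is adjacent to both $y$ and $z$. Since $z$ has no neighbour in $W$, we have $u\notin W$, and so $u\in N(W)$.

By (3.3), $u$ has no neighbour in a bag of index less than $i$. Hence $N(u)\cap W\subseteq B_i\cup B_j$, which has chromatic number at most $2M$. As $W$ is a $(q,2M)$-core, $u$ is not tame to $W$. Applying (E) to the edge $zu$ shows that $z$ is not tame to $C_j$. This contradiction proves Claim B.

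Define $L_0=L$ and
$$L_{g+1}=\{z\in L_g:\ \chi(U(z)\cap L_g)>2anM\}.$$

**Claim C.** *$L_n=\emptyset$.*

Suppose that $y_1\in L_n$. For $p=1,\dots,n$, given $y_p\in L_{n-p+1}$, Claim B allows us to choose
$$y_{p+1}\in\bigl(U(y_p)\cap L_{n-p}\bigr)\setminus\bigcup_{i\le p}\bigl(U(y_i)\setminus N(y_i)\bigr).$$
Let $D_p=C_j$, where $B_j$ is the bag containing $y_{p+1}$. Then $y_p\in\partial D_p$.

If $i\le p$ and $y_i\in\partial D_p$, then $y_{p+1}\in U(y_i)$, and so $y_{p+1}$ is adjacent to $y_i$. For $p<n$ we have $y_{p+1}\in D_p\cap\partial D_{p+1}$, so (3.5) forces $D_{p+1}\subseteq D_p$. This contradicts Lemma 3.1 and proves Claim C.

To prove (3.4), it remains to show that each layer $L'=L_g\setminus L_{g+1}$ has $\chi(L')\le7a^2nM$. Put $\Delta=6anM$.

**Claim D.** *For every $x\in L'$, we have $\chi(N(x)\cap L')\le\Delta$.*

Let $x\in B_i$. Its neighbours in bags of index at most $i$ lie in $B_i\cup U(x)$. Those in $L'$ therefore have chromatic number at most $M+2anM$.

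Suppose that $x$ has a neighbour in $L'$ in a bag of larger index. Choose such a neighbour $z\in B_j$ with $j$ maximum. If $y\in B_l$ is a neighbour of $x$ with $i<l<j$, then $x\in C_l$ by (3.5). So $z\in\partial C_l$, and hence $y\in U(z)$. Thus the remaining neighbours of $x$ in $L'$ lie in $B_j\cup(U(z)\cap L')$, which also has chromatic number at most $M+2anM$. This proves Claim D.

Let $W$ be a component of $L'$, with top $j$, and let $W'$ be a component of $W\setminus B_j$. Take $i$ and $y$ as in Claim A. Suppose that $\chi(W')>a\Delta$. Then $W'$ contains a $(q,\Delta)$-core $P$.

In $G[W'\cup\{y\}]$, take a shortest path from $y$ to $N(P)$, and let $u$ be its last vertex. The path is induced and disjoint from $P$, and only $u$ has a neighbour in $P$. By Claim D and the definition of a core, $u$ is not tame to $P$. By (E), $y$ is not tame to $C_i$, a contradiction.

Hence $\chi(L')\le M+a\Delta\le7a^2nM$. This proves (3.4), and the lemma. ∎

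### 3.3 The induction

**Lemma 3.3.** *$\mathsf S(0,3)$ holds.*

*Proof.* Let $\chi(X)>3\mu$, and let $P\subseteq X$ be minimal with $\chi(P)>3\mu$. Then $G[P]$ is connected and has minimum degree at least $3\mu\ge2w^s$.

Let $v\in N(P)$. If $v$ has at least $w^s$ neighbours in $P$, Ramsey's theorem gives a broom of length 0 from $v$ into $P$. Otherwise, any neighbour of $v$ in $P$ has at least $w^s$ neighbours in $P\setminus N(v)$, and we get a broom of length 1. So no vertex of $N(P)$ is 0-tame to $P$, and $P$ is a $(0,\mu)$-core. ∎

**Lemma 3.4.** *If $0\le q<k$ and $\mathsf S(q,a)$ holds, then $\mathsf S\bigl(q+1,\ 8a^2n^3F(Ka+1)\bigr)$ holds.*

*Proof.* Let $\mu\ge m_0$, and suppose that $Y$ contains no $(q+1,\mu)$-core. It suffices to verify the hypothesis of Lemma 3.2 with $M=(Ka+1)\mu$.

Let $R\subseteq Y$ with $\chi(R)>a\mu$. The components of $Y$ are $q$-modules of $Y$. So we may choose a $q$-module $D$ of $Y$ that is minimal subject to $\chi(D\cap R)>a\mu$.

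Since $D$ is not a $(q+1,\mu)$-core, there is a set $Z\subseteq N(D)$ of at most $K$ vertices, each $(q+1)$-tame to $D$, with $\chi(D\langle Z\rangle)\le\mu$.

Let $z\in Z$, and let $D'$ be a component of $D\setminus N(z)$. Then $D'\neq D$, because $z$ has a neighbour in $D$. Moreover, $D'$ is a $q$-module of $Y$:

* Vertices of $Y\setminus D$ are $q$-tame to $D$, and hence to $D'$.
* A vertex of $D\setminus D'$ with a neighbour in $D'$ is adjacent to $z$. If it were not $q$-tame to $D'$, then by (E), $z$ would not be $(q+1)$-tame to $D$.

The minimality of $D$ gives $\chi(D'\cap R)\le a\mu$ for every such component. So $\chi((D\cap R)\setminus N(z))\le a\mu$. The set $D\langle Z\rangle$ and the sets $D\setminus N(z)$, for $z\in Z$, cover $D$. Therefore $\chi(D\cap R)\le\mu+Ka\mu=M$. ∎

**Proof of Theorem 4.** Put $a_0=3$ and $a_{q+1}=8a_q^2n^3F(Ka_q+1)$. By Lemmas 3.3 and 3.4, $\mathsf S(k,a_k)$ holds.

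For $j\ge k$, the broom $\mathrm{Br}(j,s)$ contains $\mathrm{Br}(k,s)$. Since $G$ is $\mathrm{Br}(k,s)$-free, every connected set is therefore a $k$-module of $V(G)$.

If $\chi(R)>a_km_0$, then a minimal subset of $R$ with this property is connected and has chromatic number $a_km_0+1$. So Lemma 3.2 applies with $q=k$, $Y=V(G)$, $\mu=m_0$ and $M=a_km_0+1$. It gives
$$\chi(G)\le8a_k^2n^3F\,(a_kmw^s+1).$$
Each of $n$, $K$ and $a_k$ is bounded by a power of $w\ell|J|F$ whose exponent depends only on $k$. The theorem follows. ∎

## 4. Proofs of Theorems 1 and 2

Taking $J$ to be edgeless shows that a broom is good whenever its longest path is good.

**Corollary 4.1.** *For all $k\ge0$ and $s\ge1$ there is $c$ such that, for all $w\ge2$,*
$$f_{\mathrm{Br}(k,s)}(w)\le\bigl(w\,f_{P_{k+2}}(w)\bigr)^c .$$

*Proof.* Let $G$ be $\mathrm{Br}(k,s)$-free with $\omega(G)\le w$. Let $J$ be the edgeless graph on $s$ vertices, and put $m=w^s$ and $\ell=w+k+2$. The first hypothesis of Theorem 4 holds by Ramsey's theorem.

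A $(J,\ell)$-pattern has no clique of size $w+1$, since $G$ has none. It also has no induced $P_{k+2}$. Otherwise, one vertex from each of the first $k+1$ sets $X_i$, together with the whole last set, would induce $\mathrm{Br}(k,s)$. So Theorem 4 applies with $F=f_{P_{k+2}}(w)$. ∎

Taking $J$ to be complete gives a recurrence for paths. Recursing on both a pattern and its blocks is in the spirit of the blockade arguments used for the Erdős–Hajnal conjecture; see [6].

**Corollary 4.2.** *For every $t\ge2$ there is $c$ such that $f_{P_t}(w)\le w^{2^{c\sqrt{\log\log w}}}$ for all $w\ge4$.*

*Proof.* Write $f=f_{P_t}$. For integers $x\ge0$, let $\phi(x)=\log f(2^x)$. This is finite by [2], and $\phi(0)=0$.

Let $1\le y\le x$ be integers, and put $w=2^x$ and $r=2^{x-y}$. Let $G$ be $P_t$-free with $\omega(G)\le w$. We apply Theorem 4 with $k=t-2$, $s=1$, $J=K_r$, $m=f(r)$ and $\ell=w+t$.

Every $(J,\ell)$-pattern is $P_t$-free. It also has no clique of size $2^y+1$, since that would give a clique of size $(2^y+1)r>w$ in $G$. So we may take $F=f(2^y)$. Hence there is $C=C(t)\ge1$ such that
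$$\phi(x)\le Cx+C\phi(y)+\phi(x-y). \tag{4.1}$$

Put $d(x)=\phi(x)/x$ for $x\ge1$. For an integer $b\ge1$, summing (4.1) over $x=y,2y,\dots,by$ gives
$$d(by)\le Cb+C\,d(y).$$
By induction on $j$,
$$d(b^j)\le C^j\bigl(d(1)+jb\bigr). \tag{4.2}$$

Now let $w\ge4$ be arbitrary. Put $j=\lceil\sqrt{\log\log w}\,\rceil$ and $x=2^{j^2}$. Then $\log w\le x\le4^j\log w$. Using (4.2) with $b=2^j$,
$$\log f(w)\le\phi(x)=x\,d(x)\le(4C)^j\bigl(d(1)+j2^j\bigr)\log w .$$
Since $j\le2\sqrt{\log\log w}$, the result follows. ∎

**Proof of Theorem 1.** Double stars are good by [9]. Each $\mathrm{Br}(3,s)$ is good by Corollary 4.1, since $P_5$ is good [5]. All these trees are caterpillars, so $H$ is good by Theorem 3 and induction on the number of components. Every component of a $P_5$-free forest is a double star, which gives the last assertion. ∎

**Proof of Theorem 2.** Each component of $H$ satisfies a bound of the stated form: double stars by [9], and brooms by Corollaries 4.1 and 4.2. By Theorem 3, adding these components one at a time preserves that form, with a larger constant $c$. ∎
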